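\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{On the uniqueness of Ginzburg-Landau vortices of density one}
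\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge3$, the flat vortex of degree one is the only non-constant entire solution of the complex Ginzburg-Landau equation whose energy density at infinity is close to one. No minimality, stability or symmetry is assumed. For $n=3,4$ the conclusion holds at every density below two, and this threshold is optimal. We deduce a Gibbons-type theorem in degree one, and the smoothness of the zero sets of critical points near points of multiplicity one. The main tool is a new differential inequality, valid for all solutions of modulus less than one, which is an equality on the flat vortex.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

We study critical points of the energy
\[
E(u;\Omega)=\int_\Omega e(u)\,dx,\qquad e(u)=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2,
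\]
where $u:\Omega\subset\R^n\to\mathbb C$ and $n\ge3$. These are the smooth solutions of
\begin{equation}\label{GL}
-\Delta u=(1-|u|^2)u.
\end{equation}
In the plane, \eqref{GL} has the radial solution $U(y)=f(|y|)y/|y|$, where
\begin{equation}\label{ode}
f''+\frac{f'}r-\frac f{r^2}+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1,\quad f'>0.
\end{equation}
Set $m=n-2$. A \emph{frame} is a system of orthonormal affine coordinates $(y,z)\in\R^2\times\R^m$ on $\R^n$, of either orientation. A \emph{flat vortex} is a map equal to $U(y)$ in some frame. This class is invariant under rigid motions, phase shifts and conjugation. We measure the energy by the density
\[
\Theta(x,R)=\frac{E(u;B_R(x))}{\pi|B_1^m|\,R^m\log R},
\]
which tends to $1$ as $R\to\infty$ if $u$ is a flat vortex. We ask whether the converse is true.

The uniqueness of \emph{point} vortices is by now well understood. See Mironescu \cite{Mir} and Liu and Zhao \cite{LZ} for entire planar solutions, and Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ}, Chen, Liu, Wei and Yang \cite{CLWY} and Ignat and Nguyen \cite{IN} for minimisers in a ball. For complex-valued maps in dimension $n\ge3$, vortices have codimension two and resemble minimal surfaces at large scales \cite{LR,BBO}, and much less is known. An entire solution of density less than one is constant. This was proved by Sandier and Shafrir \cite{SS} for minimisers in $\R^3$, and by Pigati and Stern \cite{PS} in general. These results leave open the case of density one. Its analogue for the Allen-Cahn equation is the theorem of Savin \cite{Sav} and Wang \cite{Wan}. For the self-dual abelian Higgs model it was proved by De Philippis, Halavati and Pigati \cite{DHP}, for critical points if $n\le4$ and for minimisers in all dimensions.

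Our main result settles this case for all solutions of \eqref{GL}.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there is $\delta_n>0$ with the following property. If $u:\R^n\to\mathbb C$ solves \eqref{GL} and
\begin{equation}\label{dens}
\liminf_{R\to\infty}\Theta(0,R)<1+\delta_n,
\end{equation}
then $u$ is either constant or a flat vortex.
\end{theorem}

The number $\delta_n$ comes from Allard's regularity theorem. In low dimensions we find its best value.

\begin{theorem}\label{thm:low}
If $n=3$ or $n=4$, every entire solution of \eqref{GL} with $\liminf_{R\to\infty}\Theta(0,R)<2$ is either constant or a flat vortex.
\end{theorem}

The strict inequality is needed. Caselli and Picenni \cite{CP} constructed a solution in $\R^3$ which blows down to two orthogonal lines of unit density, and it extends trivially to $\R^4$.

Brezis asked whether a solution whose modulus tends to one as $|y|\to\infty$, uniformly in $z$, is independent of $z$. This is a version of the Gibbons conjecture. The helical solutions of D\'avila, del Pino, Medina and Rodiac \cite{DDMR} show that it fails in every degree at least two. In degree one, with the limit of $u$ prescribed, the answer is positive.

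\begin{corollary}\label{cor:gib}
Let $u$ be an entire solution of \eqref{GL} such that $u(y,z)-y/|y|\to0$ as $|y|\to\infty$, uniformly in $z\in\R^m$. Then $u=U(y-c)$ for some $c\in\R^2$.
\end{corollary}

Theorem \ref{thm:main} also has a local form. Consider solutions of
\begin{equation}\label{GLe}
-\eps^2\Delta u_\eps=(1-|u_\eps|^2)u_\eps\ \text{ in }\Omega,\qquad
\int_\Omega\Big[\frac12|\nabla u_\eps|^2+\frac{(1-|u_\eps|^2)^2}{4\eps^2}\Big]dx\le C|\log\eps|.
\end{equation}
Along a sequence $\eps\to0$, their energy divided by $\pi|\log\eps|$ concentrates on a stationary $m$-varifold $V$ (see Section \ref{sec:blow}).

\begin{theorem}\label{thm:loc}
Let $V$ have density one at $x_0\in\Omega$. Then $x_0$ has a neighbourhood in which, for small $\eps$, the zero set of $u_\eps$ is a smooth $m$-dimensional submanifold and $u_\eps$ has degree $\pm1$ around $\spt V$. For any zeros $x_\eps$ in this neighbourhood, a subsequence of $u_\eps(x_\eps+\eps\,\cdot)$ converges in $C^\infty_{loc}$ to a flat vortex.
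\end{theorem}

\noindent{\bf The method.} As in \cite{Wan,DHP}, we follow Allard's scheme \cite{All} and show that an excess decays with the scale. In those works the Caccioppoli inequality rests on a sharp pointwise bound of Modica type. For \eqref{GL} one needs to know that $\frac12(1-|u|^2)^2$ carries mass at least $\pi$ per unit area of the vortex, up to the energy of the tangential derivatives. The estimate of \cite{PS} gives $\pi/2$. Proposition \ref{prop:ineq} below supplies the sharp constant together with a coercive remainder. It is obtained by adding a divergence whose coefficients are built from $f$. Its proof uses only elementary bounds on $f$, and no numerical computation.

A second difficulty is that the energy of a vortex is spread over all scales. We locate the vortex by mollifying $u$ at a well chosen intermediate scale, and we recover the far field from a linear equation. The excess then decays faster than $R^{-2}$, and a monotonicity formula in the variable $z$ forces it to vanish.

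Identities with weights depending on $f$ also appear in the study of stable planar solutions in \cite{LZ}, as does the application of geometric rigidity to $U^{-1}\circ u$, which we use in Lemma \ref{lem:rig}.

\medskip

Section \ref{sec:ineq} contains the differential inequality, and Section \ref{sec:blow} describes the solution at large scales. The decay of the excess is proved in Section \ref{sec:dec}. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and the other results in Section \ref{sec:cons}. The bounds on $f$ are established in the Appendix.

\section{A sharp differential inequality}\label{sec:ineq}

For a solution $u$ we write $t=|u|^2$, $s=1-t$ and
\[
j=\operatorname{Im}(\bar u\nabla u),\qquad J_{ik}=\operatorname{Im}(\overline{\partial_iu}\,\partial_ku),\qquad T_{ik}=e(u)\delta_{ik}-\partial_iu\cdot\partial_ku.
\]
Then $\dv j=0$, $\partial_ij_k-\partial_kj_i=2J_{ik}$ and $\dv T=0$. We fix a frame and identify $y$ with the vector field $(y,0)$. Subscripts $y,z$ denote components, and $\xi^\perp=(\xi_2,-\xi_1,0)$.

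\medskip\noindent{\bf Functions of the profile.} Recall from \cite{HH,CET} that $f$ is odd and analytic. At infinity it has an expansion $f=1-\frac12r^{-2}-\frac98r^{-4}+\cdots$, which can be differentiated. With $t=f^2$, $s=1-f^2$ and $D=r\,d/dr$, put
\begin{gather*}
\chi=\frac{rf'}f,\quad v=1-\chi,\quad \vt=\frac{\chi}{1+\chi},\quad \tau=\frac{t\chi}{sv},\quad\kappa=-\frac{D\chi}{\chi v},\quad M_*=\Big(f'+\frac fr\Big)^2,\\
p=1+\kappa\vt,\quad\nu=vp,\quad\vs=\frac p\tau,\quad\lambda=\frac{\chi\vs}4,\quad\omega=v(1+\kappa-2\tau),\quad\mu=\vt\omega,\\
g=\frac{1+2\vt}4,\qquad A=\frac{\lambda(1-\mu)}s,\qquad l=-\lambda-\frac v2.
\end{gather*}
We have $0<\chi<1$, because $(r^3(f/r)')'=-r^2sf<0$. All these quantities are smooth functions of $t\in[0,1]$, and $\chi$ and $M_*$ are comparable to $s$. From now on they are evaluated at $t=|u|^2$, and a prime on them means $d/dt=D/(2t\chi)$.

Equation \eqref{ode} reads $r^2s=(1+\chi)\nu$. Logarithmic differentiation gives
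\begin{equation}\label{sys}
D\chi=-\kappa\chi v,\qquad D\tau=\tau(2\chi+2\tau v-\kappa),\qquad Dp=2p(1+\chi-\tau v-\chi p),
\end{equation}
and then
\begin{equation}\label{rel}
\begin{gathered}
ts=\frac{\nu M_*}{1+\chi},\qquad s^2=\frac{4\lambda M_*}{1+\chi},\qquad DM_*=-2\nu M_*,\qquad D\vt=-\kappa\vt(1-2\vt),\\
D\lambda=\lambda(\nu+v)-\chi\nu,\qquad Dl=\tfrac v2(1+\chi-\nu)-\lambda(\nu+v),\qquad s\,DA=-2\nu\mu\lambda.
\end{gathered}
\end{equation}
For the last formula, note that $AM_*=\frac12(s+t\chi^2)-\frac14r^2s^2$, so that $D(AM_*)=-\frac12r^2s^2$. In particular,
\[
M_*'=-\frac s\vt,\qquad A'M_*=-\lambda\omega,\qquad\frac{\chi t}{AM_*}=\frac{4\tau v}{(1+\chi)(1-\mu)}.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:ode}
For all $r>0$ we have $1<\tau<1.52$, $\ 2\le\kappa\le4$ and $p+\vt\le\tau(1+2\vt)$.
\end{lemma}

Since $v\vt\le3-2\sqrt2<0.172$ and $\chi/s=\chi+\tau v$, the lemma yields
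\begin{equation}\label{bds}
s\le\chi,\quad 2.6g\le\vs\le1+1.35\vt,\quad-0.04v\le\omega\le\frac{3v}{1+2\vt},\quad-0.007\le\mu\le\min\{\tfrac13,0.52v\}.
\end{equation}
Treating $\mu\ge0$ and $\mu<0$ separately, we also get
\begin{equation}\label{Gam}
\Gamma(\xi):=\frac{(1-\xi\mu)^2}{1-\mu}\le1.007\qquad\text{for }0.65\le\xi\le1.
\end{equation}

\noindent{\bf The vector field.} For a solution with $|u|<1$, set $\psi=\partial_1u-i\partial_2u$ and
\begin{gather*}
M=|\psi|^2=|\nabla_yu|^2+2J_{12},\qquad Q=\frac M{M_*}-1,\\
\ba=\tfrac12\nabla t,\qquad\bb=\ba+j^\perp,\qquad\bc=\tfrac12\nabla M+s\bb,\qquad\bd=\ba-\chi j^\perp.
\end{gather*}
Then $Q$, $\bc$ and $\bd$ vanish when $u=U(y)$, and in general
\begin{equation}\label{alg}
|\bb_y|^2=tM,\qquad\ba=\vt\bb+(1-\vt)\bd,\qquad j^\perp=(1-\vt)(\bb-\bd).
\end{equation}
We define
\begin{align*}
\cW&=A\bc+Q(\lambda\bb+g\bd)+l\bb+(1+l)\bd+\tfrac14\nabla|\nabla_zu|^2,\\
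\cD&=|\nabla_zu|^2+M_*Q^2+|\bd_y|^2/t.
\end{align*}

\begin{proposition}\label{prop:ineq}
There is an absolute constant $c>0$ such that every solution of \eqref{GL} satisfies
\begin{equation}\label{main}
\dv(Ty+\cW)=\tfrac12s^2+|\nabla_zu|^2+\dv\cW\ \ge\ c\,\cD
\end{equation}
wherever $0<|u|<1$. If $u=U(y)$, then $Ty+\cW\equiv0$.
\end{proposition}

Apart from \eqref{main}, we shall use only the following form of $\cW$. There are $\beta_i\in C^\infty([0,1])$ such that
\begin{equation}\label{Wform}
\cW=\nabla G+(\beta_1+Q\beta_2)\ba+\big(-\tfrac12+s\beta_3+sQ\beta_4\big)j^\perp,\qquad G=\tfrac12AM_*Q+\tfrac14|\nabla_zu|^2.
\end{equation}
Far from a vortex of degree one, the leading term $-\frac12j^\perp$ has flux $-\pi$. This is the sharp constant mentioned in the introduction.

\begin{proof}
By \eqref{GL} we have $\dv\ba=|\nabla u|^2-ts$, $\dv j^\perp=2J_{12}$ and
\[
\tfrac12\Delta M=|\nabla\psi|^2-sM+2\ba_y\cdot\bb_y,\qquad
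\tfrac14\Delta|\nabla_zu|^2\ge\tfrac14|\nabla_z\psi|^2-\tfrac s2|\nabla_zu|^2+|\ba_z|^2.
\]
Inserting these, we bound the left side of \eqref{main} from below by $I_y+I_z$, where $I_z$ collects the terms containing a $z$-derivative. We write $\doteq$ for equality up to such terms.

\step{Step 1: Computation of $I_y$.} Put
\[
P_1=\frac{\bb_y\cdot\bd_y}{(1+\chi)tM_*},\qquad P_2=\frac{|\bd_y|^2}{(1+\chi)^2tM_*},\qquad\text{so that}\quad P_1^2\le(1+Q)P_2.
\]
By \eqref{rel}, \eqref{alg} and $t|\nabla_yu|^2=|\ba_y|^2+|j_y|^2$, every function $\phi(t)$ satisfies
\begin{align*}
M_*^{-1}\dv(\phi\bb)&\doteq\phi\Big(1+Q-\frac\nu{1+\chi}\Big)+D\phi\Big(\frac{1+Q}{1+\chi}+\frac{P_1}\chi\Big),\\
M_*^{-1}\dv(\phi\bd)&\doteq\frac{\nu\phi}{1+\chi}Q+\Big[D\phi+\frac{v(\nu-1-\chi)}\chi\phi\Big]P_1+\Big[(2+2\chi-\kappa v)\phi+\frac{D\phi}\vt\Big]P_2.
\end{align*}
We apply these with $\phi=l$, $1+l$, $\lambda/M_*$ and $g/M_*$. We also use
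\[
\nabla(M-M_*)=2\bc+\frac{2s}\chi\bd,\qquad\dv(A\bc)\doteq A(|\nabla_y\psi|^2-ts^2)+2A'\ba_y\cdot\bc_y.
\]
If $M>0$, then $|\nabla_y\psi|^2\ge|\bc_y-s\bb_y|^2/M$. Hence $A(|\nabla_y\psi|^2-ts^2)$ and the terms containing $\bc_y$ add up to at least
\[
\frac AM|\bc_y|^2+2\bc_y\cdot\mathbf n\ge-\frac MA|\mathbf n|^2,\qquad\mathbf n=\frac{AsQ}M\bb_y+\frac{g-\vs\mu/4}{M_*}\bd_y.
\]
If $M=0$, then $\bb_y=\bc_y=0$ and the same bound holds, with $\frac MA|\mathbf n|^2$ read as $Ats^2$.

The resulting lower bound for $I_y$ is a polynomial in $Q,P_1,P_2$. Up to positive factors, its constant term and the coefficients of $Q$ and $P_1$ are
\begin{gather*}
2\lambda+l(1+\chi-\nu)+Dl,\qquad\lambda(1+\chi+\nu)+D\lambda+l(1+\chi)+Dl+(1+l)\nu,\\
2\nu\lambda+(1+\chi)Dl+(1+l)v(\nu-1-\chi).
\end{gather*}
All three vanish by \eqref{rel}. In particular, for $u=U(y)$ the smooth radial field $Ty+\cW=Ty+l\bb$ is divergence free, hence zero. The remaining terms give
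\begin{equation}\label{Iy}
\frac{1+\chi}{M_*}I_y\ge(1+\chi)\mathcal AP_2+\mathcal BQ^2+\mathcal CQP_1+\mathcal S(1+Q)P_2,
\end{equation}
where
\begin{align*}
\mathcal A&=\tfrac v4(4-\kappa)+\tfrac{1+\chi}2(1+2\vt-\vs),\\
\mathcal B&=\lambda\big(2+(2+\mu)\nu\big)+(g-\chi)\nu,\\
\mathcal C&=v\Big\{(1+\chi)\big[\tfrac\vs4(3p+1)-p\big]+2p\lambda\omega+\tfrac\kappa4(1-\vt)-\tfrac34\chi(p-1)-\tfrac{1+3\chi}2\Big\},\\
\mathcal S&=\frac{1+3\chi}{4\vt}\Big[2-4\tau vg\,\Gamma\Big(\frac\vs{4g}\Big)\Big]-\frac\kappa4v(1-3\chi).
\end{align*}

\step{Step 2: Coercivity of $I_y$.} We use Lemma \ref{lem:ode} and \eqref{bds} throughout. First, $\mathcal A\ge0.3\chi$ and $\mathcal A\to\frac12$ as $r\to\infty$, so $\inf\mathcal A>0$. Since $(2+\mu)p\ge2+3.9\vt$,
\[
\mathcal B/p\ge0.32\chi(1+v)+\tfrac12\chi v\vt+(g-\chi)v=\tfrac14+0.07\chi-0.18\chi v\ge0.23.
\]
Since $4vg\le8-4\sqrt3<1.072$, inequality \eqref{Gam} gives
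\[
\mathcal S\ge0.0875\,(\chi^{-1}+4+3\chi)-(1-3\chi)_+\ge0.41.
\]
To estimate $\mathcal C$, write $k=p-1\ge2\vt$. The bounds $\vs\le1+1.35\vt$, $\vs\omega\le3v$ and $\kappa\le4$ give
\[
\mathcal C/v\le\tfrac12-0.15\chi+\tfrac32\chi v+k\big(0.0125\chi-\tfrac12+\tfrac32\chi v\big)\le\tfrac12+\tfrac32\chi v,
\]
whence $\mathcal C\le0.6$. In the other direction, $\tau<1.52$ gives $\frac\vs4(3p+1)-p\ge-0.35+0.15k+0.49k^2$. Also $2p\lambda\omega\ge-0.02$, because $\omega<0$ forces $\tau>1.5$ and $p<2.02$. Using $(1+\chi)k\ge2\chi$ we obtain
\[
-\mathcal C\le v(0.37+2.05\chi)=v(0.37+1.57\chi)+0.48\chi v\le0.6(1+0.8\vt)\le0.6\sqrt p.
\]
Thus $\mathcal C^2\le0.36p$, while $4\mathcal B\mathcal S\ge0.377p$. By \eqref{Iy}, $I_y\ge c(M_*Q^2+|\bd_y|^2/t)$.

\step{Step 3: Coercivity of $I_z$.} Express $\bb,\bc,\bd$ through $\nabla M$, $\ba$ and $j^\perp$. The coefficient of $\ba$ in $\cW$ is then $\alpha_0+(1+Q)\alpha_1$, where
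\[
\alpha_0=\chi-(2+\mu)\lambda-g=\chi+As-3\lambda-g,\qquad\alpha_1=\lambda+g.
\]
Therefore
\begin{align*}
I_z={}&(A+\tfrac14)|\nabla_z\psi|^2+\frac{\alpha_1-\lambda\omega}{M_*}\nabla_zM\cdot\ba_z+\big(1-\tfrac s2+\alpha_0+(1+Q)\alpha_1\big)|\nabla_zu|^2\\
&+\Big[t+\frac{D\alpha_0+(1+Q)(D\alpha_1+2\nu\alpha_1)}\chi\Big]\frac{|\ba_z|^2}t.
\end{align*}
Now $|\nabla_zM|\le2\sqrt M|\nabla_z\psi|$ and $t|\nabla_zu|^2=|\ba_z|^2+|j_z|^2$. Completing the square, we find
\[
tI_z\ge\big(1-\tfrac s2+\alpha_0\big)|j_z|^2+\Big[2-\tfrac32s+\alpha_0+\frac{D\alpha_0}\chi+\frac{1+Q}\chi\mathcal S_z\Big]|\ba_z|^2,
\]
where
\[
\mathcal S_z=\alpha_1(\chi+2\nu)+D\alpha_1-\frac A{A+1/4}\,\frac{4\tau v\alpha_1^2}{1+\chi}\,\Gamma\Big(\frac{(1+\chi)\vs}{\chi\vs+4g}\Big).
\]
We have $4A\le1.007(1+1.35\vt)(1+0.52v)<2$ and $4\tau\alpha_1\le1.52(1+\chi)p$. So the term subtracted in $\mathcal S_z$ is at most $1.03\nu\alpha_1$. Using $\lambda\ge0.65\chi g$, $4g\ge1+\chi$ and $\nu\ge1-\chi^2$, we get
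\begin{align*}
\mathcal S_z&\ge\nu(0.97g+1.97\lambda-\chi)+\chi g+\lambda-2\vt(1-2\vt)\\
&\ge(1-\chi^2)(0.24-0.2\chi)+0.41\chi(1+\chi)-\min\{\tfrac14,2\chi\}>0.
\end{align*}
Next, $\vt\le\frac12-\frac v4$ gives $(2+\mu)\vs\le3.5$, and so $\alpha_0\ge\frac\chi8-g\ge-\frac38$. Finally, by \eqref{rel},
\begin{align*}
\frac{D\alpha_0}{\chi v}&=\frac p4(10+2\mu)-\frac\vs4\big((3+2\mu)p+3\big)-\kappa\Big(1-\frac{(1-\vt)^2}2\Big)\\
&\ge1-2.3\vt-\kappa\big(\tfrac12-\tfrac34\vt+\tfrac34\vt^2\big)\ge-1.4.
\end{align*}
Since $s\le\chi$, we conclude that $I_z\ge\frac18|\nabla_zu|^2$.
\end{proof}

\section{The solution at large scales}\label{sec:blow}

Let $Z=Z(u)=\{|u|\le\frac12\}$. We recall three known facts.

\begin{itemize}
\item[(K1)] A non-constant entire solution satisfies $|u|<1$ and $|\nabla u|^2\le s$. See \cite{Smy} and \cite[Section 2.1]{PS}.
\item[(K2)] Assume \eqref{GLe}. Along a subsequence, the energy densities divided by $\pi|\log\eps|$ converge to $|V|+|h|^2dx$, where $h$ is a harmonic one-form and $V$ is a stationary rectifiable $m$-varifold. The density of $V$ lies in $\{1\}\cup[2,\infty)$ almost everywhere. For $0<\beta<1$, the sets $\{|u_\eps|\le\beta\}$ converge to $\spt V$ locally in the Hausdorff sense. Moreover $s^2/\eps^2$ is bounded in $L^1_{loc}$. See \cite[Theorem 1.1, Corollary 1.5, Section 2.1]{PS}, which build on \cite{BBO,BOS}.
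\item[(K3)] Let $u_\eps=|u_\eps|e^{i\Phi}$ solve the equation in \eqref{GLe} in a ball, with $|u_\eps|\to1$ uniformly and $\nabla\Phi$ bounded in $L^1$. Then $\nabla\Phi$ and $s/\eps^2$ are bounded in $C^k_{loc}$ for every $k$. Consequently $\Delta\Phi=O(\eps^2)$ and $s=\eps^2|\nabla\Phi|^2+O(\eps^4)$ in $C^k_{loc}$. Indeed, the Caccioppoli inequalities for $\Phi$ and $1-|u_\eps|$ bound the energy locally, and one applies \cite[Theorem 2.1]{BOS} and the bootstrap of \cite{BBH}.
\end{itemize}

\begin{lemma}\label{lem:prop}
There is $\delta_n>0$ such that for every small $\eta>0$ there are $\sigma,R_0>0$ with the following property. Let $u$ solve \eqref{GL} in $B_R$, with $0\in Z$ and $\Theta(0,R)\le1+\delta_n$. Let $x\in Z\cap B_{\sigma R}$ and $R_0\le r\le\sigma R$. Then $\Theta(x,r)\le1+\eta$, and $Z\cap B_r(x)$ is within Hausdorff distance $\eta r$ of an $m$-disc of radius $r$ centred at $x$. The absolute value of the degree of $u$ around this disc does not depend on $r$.
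\end{lemma}

\begin{proof}
Consider any limit as in (K2) of rescalings of such solutions, with $R\to\infty$. It has $0\in\spt V$ and mass at most $(1+\delta_n)|B_1^m|$ in $B_1$. For small $\delta_n$, Allard's theorem \cite{All} shows that, in a fixed ball around $0$, $V$ is a $C^{1,1/2}$ graph with uniform bounds. Its density is below two, hence equal to one. Also $|h|\le C$ in $B_{1/2}$. By compactness, the first two assertions hold for $\sigma^2R\le r\le\sigma R$ if $\sigma$ is small and $R$ is large. We iterate this statement, taking $\eta\le\delta_n$. The discs at comparable scales are almost parallel, which gives the last assertion.
\end{proof}

Until the end of Section \ref{sec:main}, $u$ is a non-constant entire solution satisfying \eqref{dens}, and constants may depend on $u$. The set $Z$ is not empty, since otherwise (K2) would give $|u|\equiv1$. As $u$ is analytic, \eqref{main} holds almost everywhere. We put
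\[
\rho(x)=1+\dist(x,Z),
\]
and in a given frame we write $\theta=\arg y$.

\begin{lemma}\label{lem:str}
{\rm(a)} Let $x_k\in Z$, $r_k\to\infty$ and $u_k=u(x_k+r_k\,\cdot)$. Along a subsequence there is a frame, with $0\in P:=\{y=0\}$, such that $Z(u_k)\to P$, $u_k\to y/|y|$ smoothly away from $P$, $j(u_k)\to\nabla\theta$ in $L^1_{loc}$, and
\begin{equation}\label{tens}
\frac{\nabla u_k\otimes\nabla u_k}{\log r_k}\,dx\rightharpoonup\pi\,\Pi_{P^\perp}\,\cH^m|_P.
\end{equation}
Here $\Pi_{P^\perp}$ is the orthogonal projection onto $P^\perp$.

{\rm(b)} We have $|\nabla u|\le C\rho^{-1}$, $s\ge c\rho^{-2}$, $|J|\le C\rho^{-4}$, and $|\nabla^is|\le C\rho^{-2-i}$ for $i=0,1,2$.

{\rm(c)} Let $x\in Z$ and $1\le r\le R$. The number of balls of radius $r$ needed to cover $Z\cap B_R(x)$ is comparable to $(R/r)^m$. In particular $|\{\rho\le r\}\cap B_R(x)|\le Cr^2R^m$.
\end{lemma}

\begin{proof}
\step{Step 1: The energy.} By Lemma \ref{lem:prop}, $\Theta(x,r)\le1+o(1)$ as $r\to\infty$, uniformly in $x\in Z$. So the limit measure of $u_k$ has mass at most $|B_r^m|$ in each $B_r$. Since $0\in\spt V$, the monotonicity formula shows that $h=0$ and that $V$ is a plane $P=\{y=0\}$ of density one. The left side of \eqref{tens} tends to $\pi N\cH^m|_P$, with $N\ge0$ and $\operatorname{tr}N\le2$. Testing $\dv T=0$ with $y_a\varphi e_b$, $a,b\in\{1,2\}$, gives $N_{ab}=\delta_{ab}$. This proves \eqref{tens}. By (K2) we also have
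\begin{equation}\label{pot}
|Z\cap B_r(x)|+\int_{B_r(x)}s^2\le Cr^m\qquad(x\in Z,\ r\ge1).
\end{equation}

\step{Step 2: The phase.} Let $\hat j=\phi(t)j$, where $\phi$ is smooth and equal to $1/t$ for $t\ge\frac14$. Then $|d\hat j|\le C\mathbf 1_Z$ and $|\hat j-j|\le Cs$. Fix $1<q<n/(n-1)$ and $x\in Z$. By \eqref{pot} and $\dv j=0$, the field $rj(x+r\,\cdot)$ is the sum in $B_1$ of a harmonic field and a field bounded in $L^q$. Its norm $F(r)$ in $L^q(B_1)$ therefore satisfies $F(\sigma r)\le C\sigma F(r)+C_\sigma$. As $F(r)=O(\sqrt{\log r})$, iteration from infinity gives $F\le C$.

By (K3), $|\nabla u|\le C/\rho$, and $j(u_k)$ converges smoothly off $P$ and in $L^1_{loc}(\R^n)$. The limit is a divergence-free field $\mathsf d\nabla\theta+\nabla\phi_0$, with $\mathsf d\in\mathbb Z$ and $|\nabla\phi_0|\le C/|y|$. Thus $\phi_0$ is harmonic in $\R^n$, and it is constant.

\step{Step 3: The degree.} By Lemma \ref{lem:prop}, $|\mathsf d|$ is the same for all sequences $x_k,r_k$. The lower bound $\pi|\mathsf d|\log r_k-C$ for the energy of each slice \cite{Jer,San} gives $|\mathsf d|\le1$.

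Suppose that $\mathsf d=0$. Then $e(u)=o(\rho^{-2})$ as $\rho\to\infty$. On the other hand, $E(u;B_r(x))\ge cr^m\log r$ for $x\in Z$ and large $r$. Fix $x_0\in Z$, and let $H(r)$ be the energy of $u$ in $\{\dist(\cdot,Z)<r\}\cap B_{5R-4r}(x_0)$. Given $\eta>0$, a Vitali covering yields
\[
H(2r)\le\Big(1+\frac\eta{\log r}\Big)H(r)\qquad\text{for }r_\eta\le r\le R/2.
\]
By \eqref{pot} and (K1), $H(r_\eta)\le C_\eta R^m$. Hence $E(u;B_R(x_0))\le C_\eta R^m(\log R)^{2\eta}$ for $R=2^ir_\eta$, which is a contradiction. So $|\mathsf d|=1$, and (a) follows after an orthogonal change of $y$.

\step{Step 4: Conclusion.} Where $\rho$ is large, (b) follows from (a), (K3) and $tJ_{ik}=\ba_ij_k-\ba_kj_i$. Where $\rho$ is bounded, it follows from (K1) and compactness. By (a), for $x\in Z$ and large $r$, every slice normal to the approximating plane and passing through $B_{r/2}(x)$ contains a zero of $u$ in $B_{3r/4}(x)$. Hence $|Z\cap B_r(x)|\ge cr^m$. Together with \eqref{pot}, this gives (c).
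\end{proof}

The quantity $\cD$ controls the distance to a vortex, with a polynomial loss.

\begin{lemma}\label{lem:rig}
For every frame, every $x_0\in Z$ and every $N\ge1$ there is $\tilde U=e^{i\alpha}U(y-c)$, with $|c-y(x_0)|\le CN$, such that
\[
\|u-\tilde U\|^2_{H^1(B_N(x_0))}\le CN^8\int_{B_N(x_0)}\cD.
\]
\end{lemma}

\begin{proof}
Let $w=U^{-1}\circ u$. By Lemma \ref{lem:str}(b), $|w|\le CN$ and $|\nabla U(w)^{-1}|\le CN^3$ in $B_N(x_0)$. At a point where $u\ne0$, write $\bb_y=\sqrt{tM}\,\mathbf e$ with $|\mathbf e|=1$. By \eqref{alg}, with $r=|w|$,
\[
\ba_y/\sqrt t=f'(r)\,\mathbf e+O(\sqrt\cD),\qquad j^\perp/\sqrt t=(f(r)/r)\,\mathbf e+O(\sqrt\cD).
\]
This means that $\nabla_yu$ is within $C\sqrt\cD$ of $\nabla U(w)SO(2)$. So the gradient of the map $(w,z)$ is within $CN^3\sqrt\cD$ of $SO(2)\times\{I\}\subset SO(n)$. The rigidity theorem of \cite{FJM} states that, on a ball, the $L^2$ distance of a gradient from a suitable constant rotation is at most $C$ times its $L^2$ distance from $SO(n)$. Here that rotation may be taken in $SO(2)\times\{I\}$. By Poincar\'e's inequality, $\|w-e^{i\alpha}(y-c)\|_{H^1}^2\le CN^8\int\cD$, with $c$ chosen to match the means. It remains to compose with $U$.
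\end{proof}

\section{Decay of the excess}\label{sec:dec}

Let $\|\xi\|_*=\sup\{\int\xi\cdot\varphi:\varphi\in C^2_c(B_1;\R^n),\ \|\varphi\|_{C^2}\le1\}$. For $x_0\in Z$, $R\ge2$ and a given frame, define
\[
\bE(x_0,R;y)=R^{-m}\int_{B_R(x_0)}\cD+\log R\;\big\|R\,(j-\nabla\theta)(x_0+R\,\cdot)\big\|_*^2.
\]
Let $\bE(x_0,R)$ be the infimum over all frames. Lemma \ref{lem:str}(b) and $|\nabla u|^2=ts-\frac12\Delta s$ give $\cD\le C|\nabla_zu|^2+C\rho^{-6}$. Hence, by Lemma \ref{lem:str}(a,c),
\begin{equation}\label{small}
\bE(x_0,R)=o(\log R)\quad\text{as }R\to\infty,\text{ uniformly in }x_0\in Z.
\end{equation}
If two frames differ by at most $\delta R$ on $B_R(x_0)$, with $\delta\le1$, the corresponding functions $\sqrt\cD$ differ by at most $C\delta/\rho$. It follows that
\begin{equation}\label{change}
\bE(x_0,R;y')\le2\bE(x_0,R;y)+C\delta^2\log R.
\end{equation}

\begin{proposition}\label{prop:dec}
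Let $b=1/50$. There are $\sigma\in(0,1)$ and $R_0$ such that
\[
\bE(x_0,\sigma R)\le\sigma\big(\bE(x_0,R)+R^{-2-2b}\big)\qquad\text{for all }x_0\in Z,\ R\ge R_0.
\]
\end{proposition}

\begin{proof}
Take any sequence of centres $x_0$ and radii $R=1/\eps\to\infty$, and put
\[
L=|\log\eps|,\qquad X=\bE(x_0,R)+\eps^{2+2b},\qquad\delta=\sqrt{X/L}.
\]
Then $\delta\to0$ by \eqref{small}, and $\eps^{2.05}=o(\delta^2)$. It suffices to show that, for each small $\sigma$ and along a subsequence,
\begin{equation}\label{goal}
\bE(x_0,\sigma R)\le\big(C\sigma^2\log^2\sigma+o(1)\big)X,
\end{equation}
where $C$ depends neither on $\sigma$ nor on the sequence.

We rescale $B_R(x_0)$ to $B_1$ and keep the notation. Thus $e$, $T$ and $\cD$ scale like $|\nabla u|^2$, the field $\cW$ scales like $\nabla u$, and $Q,G$ are unchanged. Now $\rho=\eps+\dist(\cdot,Z)$, and
\begin{equation}\label{pt}
|\nabla u|\le\frac C\rho,\quad s\le\frac{C\eps^2}{\rho^2},\quad|\ba|+|\nabla u-iuj|\le\frac{C\eps^2}{\rho^3},\quad|J|\le\frac{C\eps^2}{\rho^4},\quad|Q|\le C\rho\sqrt\cD.
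\end{equation}
Choose a frame with excess at most $X$ and $z(0)=0$. Since $\|j-\nabla\theta\|_*\le\delta\to0$, we may assume that these frames converge to the one in Lemma \ref{lem:str}(a).

By (K3) and interior estimates for the Laplacian, the following holds in any frame with $\|j-\nabla\theta\|_*\le C\delta$. Locally in $B_1\setminus P$, and with all derivatives,
\begin{equation}\label{out}
u=|u|e^{i(\theta+\phi)},\qquad\nabla\phi=O(\delta),\qquad|u|^2=|U(y/\eps)|^2+O(\eps^2\delta),\qquad Q=O(\delta),
\end{equation}
where $\phi$ is single-valued.

We shall use the weight $\fm=\eps\rho^{-3}$. By Lemma \ref{lem:str}(c), $\int_{B_r(x)}\fm\le C\min\{r^m,r^n/\eps^2\}$, and every weak limit of $\fm\,dx$ is at most $C\cH^m|_P$. Hence the Newtonian potential of $\fm\mathbf 1_{B_1}$ is at most $CL$, and Schur's test gives
\begin{equation}\label{schur}
\|F\|^2_{H^{-1}(B_{1/2})}\le CL\int_{B_{1/2}}|F|^2/\fm.
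\end{equation}

\step{Step 1: A smooth substitute for the zero set.} Let $k_\ell$ be a standard radial mollifier at a scale $\ell\in[\eps^{19/20},\eps^{9/10}]$, and let $\Sigma=\{u*k_\ell=0\}$. The map $(y/|y|)*k_1$ is the gradient of a function of $|y|$ with positive definite Hessian in $y$. It therefore vanishes exactly on $\{y=0\}$, and does so transversally. By Lemma \ref{lem:str}, $\Sigma$ is a smooth $m$-manifold within Hausdorff distance $o(\ell)$ of $Z$. It is uniformly $C^1$-close to planes at scale $\ell$, and $\cH^m(\Sigma\cap B_r(x))$ is comparable to $r^m$ for $x\in\Sigma$. At such a point,
\[
|\nabla^\Sigma y|^2\le C\ell^2|\nabla_zu*k_\ell|^2\le C\ell^{1-n}\int_{B_\ell(x)}\rho\,|\nabla_zu|^2,
\]
because $\int_{B_\ell(x)}\rho^{-1}\le C\ell^{n-1}$. Consequently
\[
\int_{\Sigma\cap B_{3/4}}|\nabla^\Sigma y|^2\le C\int_{B_1\cap\{\rho\le2\ell\}}\frac\rho\ell\,|\nabla_zu|^2.
\]
The integral of the right side with respect to $d\ell/\ell$ is at most $CX$. We fix $\ell$ for which the right side is at most $CX/L=C\delta^2$.

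\step{Step 2: The height function.} For a small fixed $\eta_0$, let $\Sigma_0$ be the set of $x\in\Sigma\cap B_{3/4}$ such that
\[
\int_{B_r(x)}|\nabla_zu|^2\le\eta_0r^mL\qquad\text{for all }\ell\le r\le\tfrac14.
\]
By Vitali's lemma, $\cH^m(\Sigma\cap B_{3/4}\setminus\Sigma_0)\le C\delta^2$. Let $x\in\Sigma_0$. Since $\log(r/\eps)\ge L/20$, \eqref{tens} shows that the approximating planes at $x$ make a small angle with $P$ at all these scales. Hence $|y(x')-y(x)|\le|z(x')-z(x)|$ for all $x'\in\Sigma\cap B_{3/4}$.

Thus $\Sigma_0$ lies on the graph of a uniformly Lipschitz function $h$ with $\sup|h|=o(1)$. For degree reasons, every slice with $|z|\le\frac23$ meets $\Sigma\cap B_{3/4}$. With Step 1, this gives $\int_{|z|<2/3}|\nabla h|^2\le C\delta^2$. Let $\bar h$ be the mean of $h$. Along a subsequence, $(h-\bar h)/\delta\to h_0$ in $L^2(B^m_{2/3})$, with $\|h_0\|_{L^2}\le C$. In the frame $(y-\bar h,z)$, which we again call $(y,z)$, we obtain
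\begin{equation}\label{height}
\limsup\,\delta^{-2}\int_{\Sigma\cap B_{3/5}}|y-\delta\gamma(z)|^2\le C\|h_0-\gamma\|_{L^2}^2\qquad\text{for every }\gamma\in C^\infty(\R^m;\R^2).
\end{equation}
The complement of $\Sigma_0$ does not contribute, since $y=o(1)$ on it.

Steps 3 and 4 apply to any frame that converges to the limit frame and satisfies \eqref{height} and $\int_{B_1}\cD\le CX$.

\step{Step 3: The centre of the vortex.} Let $\rho_0=\ell+\sup_{Z\cap B_1}|y|=o(1)$. Where $\rho(x)\le\rho_0$, let $\fh(x)$ be the mean of $y$ over $\Sigma\cap B_{2\rho(x)+2\ell}(x)$. Elsewhere let $\fh=0$. Then $|y-\fh|\le C(\rho+\ell)$ in $B_{1/2}$. For $x'\in\Sigma$, a dyadic decomposition gives $\int_{\{|x-x'|\le2\rho+2\ell\}}(\rho+\ell)^{-m}\fm\,dx\le C$. So Jensen's inequality, Fubini's theorem and \eqref{height} yield
\begin{equation}\label{H1}
\limsup\,\delta^{-2}\int_{B_{1/2}}|\fh-\delta\gamma|^2\,\fm\le C\|h_0-\gamma\|_{L^2}^2.
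\end{equation}
Summing over $a=1,2$, define
\[
\mathfrak S_i=(y-\fh)_aJ_{ia}-\ba^\perp_i,\qquad\mathfrak R=(y-\fh)_a(\partial_au-iuj_a)-\chi u.
\]
Both expressions vanish when $u$ is a vortex centred on $\{y=c\}$ and $\fh=c$. We claim that
\begin{equation}\label{H2}
\int_{B_{1/2}}\big(|\mathfrak S|^2/\fm+|\mathfrak R|^2\big)=o(\delta^2).
\end{equation}
By \eqref{pt}, the region $\{\rho\ge\ell\}$ contributes at most $C\eps^3/\ell\le C\eps^{2.05}$. Cover the rest by balls $B_{3\ell}(x_i)$, $x_i\in Z$, such that the balls $B^i=B_{10\ell}(x_i)$ have bounded overlap. With $N=\ell/\eps$, Lemma \ref{lem:rig} provides vortices $U_i$ with centres $c_i$ such that
\[
\int_{B^i}|u-U_i|^2+\eps^2|\nabla(u-U_i)|^2\le CN^8\eps^2\int_{B^i}\cD.
\]
On $\Sigma\cap B_{7\ell}(x_i)$ we have $|y-c_i|\le C\ell|U_i*k_\ell|\le C\ell^{1-n/2}\|u-U_i\|_{L^2(B^i)}$. The same bound therefore holds for $|\fh-c_i|$ in $B_{3\ell}(x_i)\cap\{\rho\le\ell\}$. In that set,
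\[
|\mathfrak R|+\eps|\mathfrak S|\le C\eps^{-1}|\fh-c_i|+CN\big(|u-U_i|+\eps|\nabla(u-U_i)|\big).
\]
So the region $\{\rho\le\ell\}$ contributes at most $CN^{13}\eps^2X\le C\eps^{0.7}X$. This proves \eqref{H2}.

\step{Step 4: The Jacobian.} We view $j$ and $\nabla\theta$ as one-forms, so that $dj=2J$ and $d(\nabla\theta)$ is $2\pi$ times the current of $\{y=0\}$. For an $m$-form $\Psi\in C^2_c(B_{1/4})$, we claim that
\begin{equation}\label{jac}
|\langle d(j-\nabla\theta),\Psi\rangle|\le C\int_{B_{1/2}}|\fh|\,\sup_{y'}|\nabla\Psi(y',z)|\;\fm\,dx+o(\delta)\|\Psi\|_{C^2}.
\end{equation}
Let $F_\xi(y,z)=(\xi y,z)$. The homotopy formula gives
\[
\Psi=F_0^*\Psi+d\Psi_1+\iota_y\Psi_2,\qquad\Psi_2=\int_0^1F_\xi^*d\Psi\,\frac{d\xi}\xi,\qquad|\Psi_1|\le C\|\Psi\|_{C^0}.
\]
The integral converges, since each term of $d\Psi$ contains some $dy_a$. Multiply by $\eta J$, where $\eta(y)$ equals $1$ for $|y|\le0.3$ and $0$ for $|y|\ge\frac13$, and integrate. We have $\int\eta J_{12}\,dy=\pi+O(\eps^2)$, and $J=O(\eps^2)$ where $\nabla\eta\ne0$. So the first two terms contribute $\pi\int_{\{y=0\}}\Psi+O(\eps^2)\|\Psi\|_{C^0}$. The third is $-\int\eta\,\iota_yJ\wedge\Psi_2$, and
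\[
y_aJ_{ia}=\fh_aJ_{ia}+\mathfrak S_i+\ba_i^\perp.
\]
Here $|J|\le C\fm$, and $\int|\mathfrak S|=o(\delta)$ by \eqref{H2}. After an integration by parts, $\ba^\perp=-\frac12(\nabla s)^\perp$ contributes $O(\eps^2L)\|\Psi\|_{C^2}$. This proves \eqref{jac}.

By \eqref{H1}, the right side of \eqref{jac} is at most $C\delta\|\Psi\|_{C^2}$. In the original frame, the left side is at most $C\delta\|\Psi\|_{C^3}$ by the definition of the excess. Comparing the two frames, with $\Psi=y_a\varphi\,dz$, gives $|\bar h|\le C\delta$. By \eqref{change}, the translated frame has excess at most $CX$.

Steps 5 to 7 apply to any frame that satisfies \eqref{height}, has excess at most $CX$, and converges to the limit frame.

\step{Step 5: The dilation defect $\Lambda=y\cdot\nabla_yu-\chi u$.} We claim that, for smooth $\gamma$,
\begin{equation}\label{Lam}
\limsup X^{-1/2}\|\Lambda-\delta\gamma\cdot\nabla_yu\|_{L^2(B_{1/4})}\le C\|h_0-\gamma\|_{L^2}.
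\end{equation}
Let $Y=y-\delta\gamma(z)$ and $w=Y\cdot j_y$. Then
\[
\Lambda-\delta\gamma\cdot\nabla_yu=iuw+\mathfrak R+(\fh-\delta\gamma)\cdot(\nabla_yu-iuj_y).
\]
By \eqref{pt}, \eqref{H1} and \eqref{H2}, the last two terms are $O(\delta)=o(\sqrt X)$ in $L^2$. From $\Delta j_a=2\partial_iJ_{ia}$, $\dv j=0$ and $\dv\ba^\perp=0$ we get
\[
\Delta w=2\partial_i\big[(\fh-\delta\gamma)_aJ_{ia}+\mathfrak S_i\big]-2\dv_zj_z-\delta\,\partial_i\gamma_a(\partial_ij_a+\partial_aj_i)-\delta\,\Delta\gamma\cdot j_y.
\]
By \eqref{schur}, \eqref{H1} and \eqref{H2}, the bracket has $H^{-1}$ norm at most $(C\|h_0-\gamma\|_{L^2}+o(1))\sqrt X$. The other terms are $O(\sqrt X)$ in $H^{-1}$, as $\|j\|_{L^2}\le C\sqrt L$. Moreover $w=y\cdot(j-\nabla\theta)-\delta\gamma\cdot j_y$, so $w/\sqrt X\to0$ in distributions.

By elliptic regularity, $w/\sqrt X=w_1+w_2$ in $B_{1/4}$, where $\|w_1\|_{L^2}\le C\|h_0-\gamma\|_{L^2}+o(1)$ and $w_2$ is precompact in $L^2$. Any limit of $w_2$ is a weak limit of $-w_1$, so it obeys the same bound. This proves \eqref{Lam}.

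\step{Step 6: $h_0$ is harmonic in $B^m_{1/8}$.} Let $\varphi\in C_c^\infty(B^m_{1/8})$, let $\eta(|y|)$ be a cut-off supported in $\{|y|<\frac18\}$, and let $\xi=(\varphi+\frac12|y|^2\Delta\varphi)e_a-y_a\nabla\varphi$. Then
\[
T:\nabla\xi=-\Delta\varphi\;\partial_au\cdot(y\cdot\nabla_yu)+O\big(|y|^2|\nabla u||\nabla_zu|+|\nabla_zu|^2\big).
\]
By \eqref{tens}, the integral of the error is $o(\sqrt{LX})$. Also $\int\eta\,T:\nabla\xi=-\int T\xi\cdot\nabla\eta$. This quantity vanishes for $U(y/\eps)$, so it is $O(\delta)$ by \eqref{out}. Finally, $\int\eta\,\Delta\varphi\,\chi u\cdot\partial_au=O(\eps^4)$ after an integration by parts. Hence
\[
\int\eta\,\Delta\varphi\;\partial_au\cdot\Lambda=o(\sqrt{LX}).
\]
By \eqref{Lam} and \eqref{tens}, $|\int\gamma_a\Delta\varphi|\le C_\varphi\|h_0-\gamma\|_{L^2}$. We let $\gamma\to h_0$.

\step{Step 7: The Caccioppoli inequality.} We claim that
\begin{equation}\label{cacc}
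\int_{B_\sigma}\cD\le C\sigma^{-2}\int_{B_{4\sigma}}|\Lambda|^2+o(X).
\end{equation}
Let $\eta(|y|)$ and $\zeta(|z|)$ be cut-offs equal to $1$ on $[0,\frac32\sigma]$ and to $0$ beyond $2\sigma$. With $\mathcal F=Ty+\cW$, Proposition \ref{prop:ineq} gives
\[
c\int\eta\zeta^2\cD\le-\int\zeta^2\nabla\eta\cdot\mathcal F_y-\int\eta\,\nabla\zeta^2\cdot\mathcal F_z.
\]
Recall that $\mathcal F$ vanishes for $U(y/\eps)$. By \eqref{Wform} and \eqref{out}, $y\cdot\mathcal F=\frac12\partial_\theta\phi+O(\delta^2)$ where $\zeta\nabla\eta\ne0$. So the first integral on the right is $O(\delta^2)=o(X)$. For the second we write
\[
\mathcal F_z=-\nabla_zu\cdot\Lambda+\nabla_zG+Q\beta_2\ba_z+\nabla_zG_0(t),\qquad2G_0'=\beta_1-\chi,\quad G_0(1)=0.
\]
The first term produces the integral in \eqref{cacc}, by Young's inequality. By \eqref{pt}, $\int|G|\le C\eps^2\sqrt{LX}=o(X)$. Splitting the domain at $\rho=\sqrt\eps$, we also get
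\[
\int|Q||\ba_z|\le C\sqrt\eps\,X+C\eps^{3/2}\sqrt X=o(X).
\]

It remains to show that $\int\eta\,\Delta\zeta^2\,G_0(t)=o(X)$. Let $J_*=\vt(1-\vt)M_*$, which is comparable to $s^2$. Then $G_0=c_0(s-\frac12s^2)+G_1J_*$ for a constant $c_0$ and a bounded continuous function $G_1(t)$. The equation gives
\[
s-\tfrac12s^2=2\eps^2e+\tfrac12\eps^2\Delta s.
\]
Testing $\dv T=0$ with $\eta\nabla\zeta^2$ gives $\int\eta\,\Delta\zeta^2\,e=O(X+\delta)$. So the first part of $G_0$ contributes $O(\eps^2X+\eps^2\delta+\eps^4L)=o(X)$.

For the second part, $tJ_{12}=\ba\cdot j^\perp$ and \eqref{alg} give $|\eps^2J_{12}-J_*|\le C\min\{\eps\sqrt\cD,\eps^4\rho^{-4}\}$. Splitting again at $\rho=\sqrt\eps$, we find
\[
\int|\eps^2J_{12}-J_*|\le C\eps^{3/2}\sqrt X+C\eps^3=o(X).
\]
Finally, since $u$ has degree one, $\int\eta\,G_1(t)J_{12}\,dy=\pi\int_0^1G_1+O(\eps^2)$ on every slice. As $\int\Delta\zeta^2\,dz=0$, this proves \eqref{cacc}.

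\step{Step 8: Change of plane.} Let $h_1$ be the first-order Taylor polynomial of $h_0$ at $0$. By Step 6, $|h_0-h_1|\le C|z|^2$ in $B^m_{1/10}$. Pass to a frame with $y'=y-\delta h_1(z)+O(\delta^2)$ and $z'=z+O(\delta)$. By \eqref{change} its excess is at most $CX$, and it satisfies \eqref{height} with $h_0-h_1$ in place of $h_0$. We now work in this frame. By \eqref{cacc}, \eqref{Lam} and \eqref{tens},
\begin{equation}\label{d1}
\sigma^{-m}\int_{B_\sigma}\cD\le CX\sigma^{-m-2}\int_{B^m_{4\sigma}}|h_0-h_1|^2+o(X)\le(C\sigma^2+o(1))X.
\end{equation}

Let $\varphi$ be admissible in the definition of $\|\cdot\|_*$. Put $\varphi_\sigma=\sigma^{1-n}\varphi(\cdot/\sigma)$, and let $F$ be its Newtonian potential, cut off between $B_{1/32}$ and $B_{1/16}$. Then $\|\varphi_\sigma+\Delta F\|_{C^2}\le C\sigma$, and $|\nabla^iF|\le C\sigma(\sigma+|x|)^{2-n-i}$ for $i\le3$. Since $j-\nabla\theta$ is divergence free, its pairing with $\Delta F$ is bounded by \eqref{jac} with $\Psi=*dF$. Using \eqref{H1} we get, uniformly in $\varphi$,
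\[
\delta^{-1}\Big|\int(j-\nabla\theta)\cdot\varphi_\sigma\Big|\le C\sigma+C\int_{B^m_{1/10}}\frac{\sigma|z|^2\,dz}{(\sigma+|z|)^n}+o(1)\le C\sigma|\log\sigma|+o(1).
\]
Together with \eqref{d1}, this is \eqref{goal}.
\end{proof}

\section{Uniqueness of the flat vortex. Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step{Step 1: The asymptotic plane.} We iterate Proposition \ref{prop:dec} from the radius $\sigma^{-k}R$ down to $R$, and let $k\to\infty$. By \eqref{small},
\[
\bE(x_0,R)\le CR^{-2-2b}\qquad\text{for all }x_0\in Z,\ R\ge R_0.
\]
Consider almost optimal frames at the scales $R$ and $2R$. The second term of the excess shows that their oriented planes $\{y=0\}$ are within $CR^{-b}/\sqrt{\log R}$ of each other in $B_R(x_0)$. Summing over dyadic scales and using \eqref{change}, we find one frame such that
\begin{equation}\label{fin}
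\bE(x_0,R;y)\le CR^{-2-2b}\qquad\text{for all large }R.
\end{equation}
Since \eqref{fin} determines the oriented plane, the same frame serves for all $x_0\in Z$, with uniform constants. Taking $R$ large and fixed shows that $|y|\le C$ on $Z$. For large $|y|$ we apply \eqref{out} at the scale $R=4|y|$. This gives, uniformly in $z$,
\begin{equation}\label{far}
u=|u|e^{i(\theta+\phi)},\qquad|\nabla\phi|\le C|y|^{-2-b},\qquad s+|y||\nabla s|\le C|y|^{-2}.
\end{equation}

\step{Step 2: The energy of the slices.} Put
\[
\mathcal T(z)=\int_{\R^2}|\nabla_zu|^2\,dy,\qquad H(z)=\int_{\R^2}\big(e(u)-e(U)\big)\,dy.
\]
By \eqref{far}, both integrands are $O((1+|y|)^{-3})$. By \eqref{fin} and \eqref{far}, $\int_{B^m_R}\mathcal T\le CR^{m-2-2b}$.

The map $U$ minimises the planar energy in every disc, for its own boundary values \cite{Mir,DFK}. By \eqref{far}, a slice of $u$ can be joined to some $e^{i\alpha}U$ in an annulus $\{S<|y|<2S\}$, with a change of energy $O(1/S)$. Letting $S\to\infty$, we obtain
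\begin{equation}\label{HT}
2H\ge\mathcal T\ge0.
\end{equation}

Suppose that $\int_{B_N(0,z_k)}\cD\to0$ for every $N$. By Lemma \ref{lem:rig}, a subsequence of $u(y,z+z_k)$ converges to some $e^{i\alpha}U(y-c)$, and $c=0$ by \eqref{far}. So $H(z_k)\to0$ by dominated convergence. For each $N$, \eqref{fin} shows that the mean over $z\in B_R^m$ of $\int_{B_N(0,z)}\cD$ tends to zero as $R\to\infty$. Since $H$ is bounded, it follows that
\[
I(R):=R^{-m}\int_{B^m_R}H\longrightarrow0\qquad\text{as }R\to\infty.
\]

\step{Step 3: Monotonicity.} We integrate $\dv(T(0,z))=m\,e(u)-|\nabla_zu|^2$ over $\{|y|<S,\ |z|<R\}$, subtract the same identity for $U$, and let $S\to\infty$. The lateral term disappears by \eqref{far}, and we get
\[
I'(R)=R^{-m}\int_{|z|=R}\int_{\R^2}\Big|\frac z{|z|}\cdot\nabla_zu\Big|^2-R^{-m-1}\int_{B^m_R}\mathcal T.
\]
On the one hand $I'\ge-CR^{-3-2b}$, so $I(R)\le CR^{-2-2b}$ by Step 2. On the other hand \eqref{HT} gives $I'\ge-2I/R$, so $R^2I(R)$ is non-decreasing. As it is non-negative and tends to zero, it vanishes. Thus $\mathcal T=0$, and $u$ does not depend on $z$. Now \eqref{fin} forces $\cD=0$, and Lemma \ref{lem:rig} shows that $u$ is a flat vortex.
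\end{proof}

\section{Consequences. Proofs of Theorems \ref{thm:low} and \ref{thm:loc} and Corollary \ref{cor:gib}}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
By (K2) there are points of $Z(u_\eps)$ tending to $x_0$. After rescaling by $\eps$, Lemma \ref{lem:prop} applies in a small fixed ball around them. Take $\eta<\delta_n$ there. Let $x_\eps$ be points of $Z(u_\eps)$ in a smaller fixed ball. By interior estimates, a subsequence of $u_\eps(x_\eps+\eps\,\cdot)$ converges smoothly to an entire solution. This solution has $0\in Z$ and $\Theta(0,r)\le1+\eta$ for $r\ge R_0$, so it is a flat vortex by Theorem \ref{thm:main}.

In particular, for small $\eps$ the gradient of $u_\eps$ has rank two at every zero in that ball, so the zero set is a smooth submanifold. The degree is $\pm1$ at the scale $R_0\eps$, and hence at all the scales covered by Lemma \ref{lem:prop}.
\end{proof}

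\begin{proof}[Proof of Theorem \ref{thm:low}]
We may assume that $u$ is not constant and that $0\in Z$. Some blow-down of $u$ has a varifold of density less than two at the origin. By a diagonal argument, a tangent cone $V$ of this varifold is itself a blow-down of $u$, with no diffuse part. The density of $V$ is less than two everywhere, and hence equal to one almost everywhere by (K2).

If $n=3$, then $V$ is a line or a union of three rays. If $n=4$, its link is a finite geodesic net \cite{AA} whose vertices are triple junctions. If there is no vertex, the link is a single great circle, by the density bound.

Suppose that there is a triple junction. Take a small two-sphere around it which meets $\spt V$ transversally in three points. The rescaled solutions do not vanish on this sphere outside three small discs, so their degrees around the discs add up to zero. By Theorem \ref{thm:loc} each degree is $\pm1$, which is impossible. Hence $V$ is a plane of density one, and Theorem \ref{thm:main} applies.
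\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gib}]
For large $|y|$, the phase of $u$ has bounded oscillation in $B_{|y|/2}(y,z)$ and solves $\dv(t\nabla\Phi)=0$. By the Caccioppoli inequality, (K3) applies after rescaling. It gives $e(u)=(\frac12+o(1))|y|^{-2}$ as $|y|\to\infty$, uniformly in $z$. Since $e(u)$ is bounded, $\Theta(0,R)\to1$. So $u$ is a flat vortex, and its behaviour at infinity forces $u=U(y-c)$.
\end{proof}

\appendix
\section{Appendix. Proof of Lemma \ref{lem:ode}}

Put $\beta=\tau-1$ and $q=\chi+\tau v=1+\beta v$. The last two equations in \eqref{sys} can be written as
\[
D\tau=\tau(2q-\kappa),\qquad D\kappa=\kappa^2(1-2\chi)-2\kappa\chi+2(\kappa+1/\vt)(1-\tau v).
\]
As $r\to\infty$ we have $\chi\sim r^{-2}$, $\beta\sim3r^{-2}$ and $\kappa\to2$. As $r\to0$ we have $v\sim r^2/4$ and $\tau\to\tau_0>0$, and the system gives
\begin{equation}\label{zero}
\kappa=2+\tfrac13(7-4\tau_0)v+O(v^2),\qquad D\log\tau=\tfrac13(10\tau_0-13)v+O(v^2).
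\end{equation}

\step{Step 1: $1<\tau<1.52$ on $[0,\infty)$.} At a critical point $r>0$ of $\tau$ we have $\kappa=2q$, and then
\[
D^2\tau=-\frac{2\tau v}\chi\Big[3\chi-\beta(1-\chi+10\chi^2)-6\beta^2\chi^2v\Big].
\]
The bracket is concave in $\beta$ and positive at $\beta=-1$ and $\beta=0$. So $\tau$ has no interior minimum with $\tau\le1$. For $\beta\ge0.52$, the inequality $\chi^2\ge\frac23\chi-\frac19$ shows that the bracket is at most $-(0.34-2.26\chi+4.12\chi^2)<0$. So $\tau$ has no interior maximum with $\tau\ge1.52$. By \eqref{zero}, $\tau$ initially decreases if $\tau_0\le1$ and initially increases if $\tau_0\ge1.52$. Since $\tau\to1$ at infinity, the claim follows.

\step{Step 2: $\kappa\ge2$.} By \eqref{zero}, $\kappa>2$ for small $r>0$. Suppose that $\kappa<2$ on a maximal interval $(r_1,r_2)$. There $D\tau>0$, so $r_2<\infty$ and $\beta(3+1/\chi)$ is strictly increasing. Where $\kappa=2$ we have $D\kappa=2v[3-\beta(3+1/\chi)]$. Thus $D\kappa(r_1)\le0$ implies $D\kappa(r_2)<0$, a contradiction.

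\step{Step 3: $\kappa\le4$.} Where $\kappa=4$ we have
\[
D\kappa=2\Big(5+\frac1\chi\Big)(\bar\tau-\tau v),\qquad\bar\tau=\frac{1+13\chi-20\chi^2}{1+5\chi}.
\]
Suppose that $\kappa>4$ on a maximal interval $(r_1,r_2)$; necessarily $0<r_1<r_2<\infty$. Then $\tau v\le\bar\tau$ at $r_1$ and $\tau v\ge\bar\tau$ at $r_2$. But at any point of $[r_1,r_2]$ where $\tau v=\bar\tau$,
\[
D(\tau v-\bar\tau)=2q\bar\tau-\kappa v\,\frac{1+10\chi+85\chi^2}{(1+5\chi)^2}\le-\frac{2v(1-8\chi-5\chi^2+300\chi^3)}{(1+5\chi)^2}<0.
\]
Indeed, the minimum of the cubic on $[0,1]$ is $0.45$, attained at $\chi=0.1$. This is a contradiction.

\step{Step 4: $F:=\tau(1+2\vt)-p-\vt\ge0$.} At infinity $F\sim2r^{-2}>0$, so it suffices to show that $DF<0$ at every zero of $F$. At such a point $\beta=(\kappa-1)\vt/(1+2\vt)$, and \eqref{sys} gives
\[
-DF=2\beta(\beta v-\chi)+q\big(\kappa(1+\vt)-2\tau\big).
\]
Since $1+2\vt\ge1+\chi$ and $\kappa\ge2$, we have $2\beta(1+\chi)\le2(\kappa-1)\vt\le\kappa(1+\vt)-2$. That is, $\kappa(1+\vt)-2\tau\ge2\beta\chi$. As $q>1$, we conclude that $-DF\ge2\beta^2v>0$. \qed

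\end{document}
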